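\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\bsi}{{\bar\sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\sD}{\mathsf D}
\newcommand{\bn}{\mathbf n}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Phase separation in dilute Bose mixtures\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two species of bosons in three dimensions, with arbitrary masses and with bounded repulsive pair potentials of finite range whose coupling constants satisfy $g_{12}^2>g_{11}g_{22}$. We prove that at small density $\rho$ and at all temperatures $0<T\le c\rho^{4/5}$ the infinite system has a first order phase transition, in which the mixture splits into two almost pure phases. No symmetry between the species is assumed. In particular, two dilute gases which differ only in their mass always separate at low temperature.
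\end{abstract}

\section{Introduction}\label{s:intro}

We consider two species of bosons, labelled by $\si\in\{1,2\}$, on the torus $\La=(\mathbb R/\ell\mathbb Z)^3$. The grand canonical Hamiltonian acts on the bosonic Fock space over $L^2(\La;\mathbb C^2)$ as
\begin{equation}\label{ham}
H=\sum_i\big(-\kappa_{\si_i}\nabla_i^2-\mu_{\si_i}\big)+\sum_{i<j}v_{\si_i\si_j}(x_i-x_j),
\end{equation}
where $\kappa_\si=\hbar^2/2m_\si>0$ and $\mu=(\mu_1,\mu_2)$ are the chemical potentials. The potentials $v_{11}$, $v_{22}$ and $v_{12}=v_{21}$ are bounded, nonnegative and radial. They vanish for $|x|>R_0$ and are bounded away from zero near the origin. Their strength at low density is measured by the coupling constants
\begin{equation}\label{g}
g_{\si\si'}=\inf_{f(\infty)=1}\int_{\mathbb R^3}(\kappa_\si+\kappa_{\si'})|\nabla f|^2+v_{\si\si'}f^2
=4\pi(\kappa_\si+\kappa_{\si'})\,a_{\si\si'},
\end{equation}
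$a_{\si\si'}$ being the scattering lengths. The pressure at temperature $T>0$ is
\[
P(T,\mu)=\lim_{\ell\to\infty}\frac T{|\La|}\log\Tr e^{-H/T};
\]
see \cite{Ru,AN} for the existence of the limit and its independence of the boundary conditions. It is convex in $\mu$, and its subdifferential $\partial P(T,\mu)$ is the set of densities $\rho=(\rho_1,\rho_2)$ which are in equilibrium at $\mu$. A first order transition occurs when this set has more than one point.

The mean field energy density $\frac12\sum g_{\si\si'}\rho_\si\rho_{\si'}$ fails to be convex exactly when
\begin{equation}\label{imm}
g_{12}^2>g_{11}g_{22}.
\end{equation}
It then predicts that a mixture of density $\rho$ splits into two pure gases of densities
\[
\bar\rho^{(1)}=\big(\rho_1+\sqrt{g_{22}/g_{11}}\,\rho_2,\;0\big),\qquad
\bar\rho^{(2)}=\big(0,\;\rho_2+\sqrt{g_{11}/g_{22}}\,\rho_1\big).
\]
We prove that the many-body system behaves in this way at fixed density and fixed positive temperature.

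\begin{thm}\label{main}
Assume \eqref{imm}. For every $\delta>0$ there is $\eps_0>0$ with the following property. If
\[
0<|\rho|\le\eps_0,\qquad \min(\rho_1,\rho_2)\ge\delta|\rho|,\qquad 0<T\le\eps_0|\rho|^{4/5},
\]
then there are $\mu$ and two distinct points $\rho^{(1)},\rho^{(2)}\in\partial P(T,\mu)$ such that $\rho$ lies on the segment between them and
\[
|\rho^{(\si)}-\bar\rho^{(\si)}|\le\delta|\rho|,\qquad\si=1,2.
\]
\end{thm}

Thus the pressure is not differentiable at $\mu$, and its Legendre transform, the free energy, is exactly affine on a segment through $\rho$. The condition on $T$ says that the thermal pressure $T^{5/2}$ is small compared with the interaction energy $g|\rho|^2$. It allows temperatures far above the chemical potential, which is of order $|\rho|$.

A special case is the separation of bosonic isotopes, predicted at zero temperature by Chester \cite{Ch}.

\begin{cor}
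If $v_{11}=v_{12}=v_{22}$ and $m_1\ne m_2$, then \eqref{imm} holds, and so does the conclusion of Theorem \ref{main}.
\end{cor}

Indeed the infimum in \eqref{g} is a concave function of $\kappa_\si+\kappa_{\si'}$. It is strictly increasing because the minimizer is not constant. Hence $g_{12}\ge(g_{11}+g_{22})/2>\sqrt{g_{11}g_{22}}$.

Condition \eqref{imm} is the standard immiscibility criterion for cold gases \cite{HS,Ti,AC}, and the separation has been observed \cite{PPW}. The effect of temperature has been studied by perturbation theory and by simulation \cite{OGS,Sp}. On the mathematical side, segregation is well understood for minimizers of the Gross--Pitaevskii functional \cite{AR,GM}. For the many-body problem, Michelangeli, Nam and Olgiati \cite{MNO} derived that functional for trapped mixtures, and Olivieri \cite{Ol} obtained a second order expansion of the energy in the thermodynamic limit. These two papers concern ground states and assume the inequality opposite to \eqref{imm}. An asymptotic formula would in any case not give Theorem \ref{main}, since a smooth convex function can be arbitrarily close to one with a corner. We know of no earlier proof of phase separation for \eqref{ham} at positive temperature.

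Demixing is known for the quantum Widom--Rowlinson model with Boltzmann statistics \cite{CP,Io}, by arguments which use the symmetry between the species. For classical particles without symmetry, coexistence has been proved by Pirogov--Sinai theory \cite{PS,BKL,LMP} and by reflection positivity \cite{HJLP}. Neither method applies directly here. No spatial reflection positivity is known for \eqref{ham}. The Pirogov--Sinai scheme controls the pure phases through decay of correlations, whereas our pure phases are expected to be gapless superfluids. (Condensation in infinite volume for one species is the subject of the recent preprint \cite{OAI}. We only need condensation in boxes comparable with the healing length.)

Our proof is a Peierls argument. As in the theory of Kac potentials \cite{LMP,Pr}, contours are defined by coarse graining and their probability is bounded through a variational problem. The main point is to show that a region of arbitrary size and shape, occupied by one phase, has at least the bulk free energy, up to an error much smaller than the cost of an interface on its boundary. We do this by filling the complement of the region with a translation invariant state of the same phase. Strong subadditivity of the entropy bounds the free energy of the filling with no error at all. The two condensates are then joined at a small cost: we measure their phases in the parts that are discarded, align them, and interpolate the field operators across a thin layer.

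We leave two questions open. We expect the theorem to hold for hard cores, but the interpolation uses $\int v_{\si\si'}<\infty$. We also expect separation to persist up to temperatures of order $|\rho|^{2/3}$. There both phases contain thermal clouds of both species and are no longer almost pure.

Outline of the paper: in Section \ref{s:cont} we fix the scales, define contours and state the Peierls bounds. In Section \ref{s:var} we reduce these bounds to an inequality for the free energy functional. Section \ref{s:energy} estimates the energy contained in a contour. Section \ref{s:glue} introduces the states used as fillings and joins them to an arbitrary state. The variational inequality is proved in Section \ref{s:lower}, and Theorem \ref{main} in Section \ref{s:proof}. The appendices contain the local energy bounds and a trace inequality.

\section{Contours}\label{s:cont}

{\bf Units.} Given $\rho$, define the large parameter $N$ by $N^{-2}=\sqrt{g_{11}}\rho_1+\sqrt{g_{22}}\rho_2$. From now on lengths are measured in units of $N$, the order of the healing length, and energies in units of $N^{-2}$. We keep the symbols $H,\La,\mu,T$ for the rescaled objects. The potentials become $v^N_{\si\si'}(x)=N^2v_{\si\si'}(Nx)$. They have range $R_0/N$, integral of order $1/N$ and coupling constants $g_{\si\si'}/N$. A unit cube typically contains a number of particles of order $N$, so we divide densities by $N$. Then $\rho$ becomes $N^2\rho$, the two pure densities become
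\[
r^{(1)}=(g_{11}^{-1/2},0),\qquad r^{(2)}=(0,g_{22}^{-1/2}),
\]
and the mean field coexistence point is $\mu^*=(g_{11}^{1/2},g_{22}^{1/2})$. The small parameter of the problem is
\[
\vartheta=N^{-1}+TN^{-2/5}+|\mu-\mu^*|.
\]

\medskip\noindent
{\bf Scales.} We first choose a small accuracy $\eta>0$, then a length $M\ge\eta^{-2}$, then a length $L$ much larger than $M$, and finally $\vartheta$ small. Both $M$ and $L$ are powers of $4$, and $h=M^{-1/2}\le\eta$. The side of the torus is $mL$ with $m$ a large integer. We use the nested partitions of $\La$ into cubes of sides $h$, $1$, $M$ and $L$. They are called \emph{$h$-cubes}, \emph{unit cubes}, \emph{blocks} and \emph{cells}. Spatial distances are taken in the maximum norm.

The constants $c,C>0$ depend only on the masses and the potentials, and $C_M$ may also depend on $M$. We write $o(1)$ for a quantity which tends to $0$ as $\vartheta\to0$ at fixed $\eta,M,L$, uniformly in $m$ and in all the sets and states involved.

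\medskip\noindent
{\bf Phase labels.} Let $n_\si(E)$ be the number of particles of species $\si$ in $E$, and $n_\si(\phi)$ the sum of a function $\phi$ over their positions. We put $\bn=(n_1,n_2)$, $n=n_1+n_2$ and $\bsi=3-\si$. The law of the particle configuration in the Gibbs state is denoted by $\mathbb P$.

The cells $\La_z$ are indexed by $z\in(\mathbb Z/m\mathbb Z)^3$, and we identify a set of cells with its union. Two cells are \emph{adjacent} if their indices are at distance one. Set
\[
\phi_z(x)=\big(1-\dist(x,\La_z)/L\big)_+^2,\qquad \varrho_z=\frac{\bn(\phi_z)}{N\int\phi_z}\in\mathbb R^2 .
\]
Let $I_\si$ be the open disc of radius $\eta$ around $r^{(\si)}$, and $I_0$ the complement of $I_1\cup I_2$. The \emph{label} $\xi_z\in\{0,1,2\}$ is defined by $\varrho_z\in I_{\xi_z}$. A cell is \emph{correct} if it has a nonzero label which is shared by all adjacent cells. Otherwise it is \emph{incorrect}. The \emph{contours} are the connected components of the set of cells whose index is within distance $3$ of that of an incorrect cell.

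\medskip\noindent
{\bf Geometry of contours.} Fix an integer $j\ge0$ with $2^j\le m/4$. A contour is \emph{small} if its set of indices has diameter less than $2^j$, and \emph{large} otherwise. A small contour lies in a box of side at most $2^j$ cells, and we may regard it as a subset of $\mathbb Z^3$. Its \emph{hull} is its union with the bounded components of its complement.

The cells on the two sides of the boundary of a hull form a connected set, see \cite[Section 7.2]{FV}. They are correct, so they have a common label. Two hulls are either nested or disjoint and not adjacent. A large contour does not fit into a hull, so it neither meets nor is adjacent to one.

We erase the small contours by giving every cell of a maximal hull the label of the boundary of that hull. Let $\cC$ be the union of the large contours. Let $\Om_\si$ be the union of the cells outside $\cC$ which now have label $\si$, and $\partial_\si$ the union of the cells of $\cC$ adjacent to $\Om_\si$. Write $k$ for the number of cells in $\cC$, and $\La_z^*$ for the cube of side $5L$ concentric with $\La_z$. By construction:

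\begin{itemize}
\item[(G1)] $\La$ is the disjoint union of $\Om_1$, $\Om_2$ and $\cC$, and $\Om_1$ is not adjacent to $\Om_2$.
\item[(G2)] All cells of $\partial_\si$ have label $\si$.
\item[(G3)] At least $k/7^3$ cells $z$ of $\cC$ are incorrect. For each of them $\La_z^*$ lies in the \emph{core} $\cC^0=\cC\setminus(\partial_1\cup\partial_2)$.
\end{itemize}

A \emph{contour system} is a pair $(\cC,\xi^*)$ with $\cC\neq\emptyset$ which arises in this way from some labelling and some $j$, where $\xi^*$ is the restriction of the labelling to $\cC$. By (G1) and (G2) it determines $\Om_1$ and $\Om_2$.

\begin{thm}[The Peierls bounds]\label{peierls}
Let $\eta,M,L,\vartheta$ be chosen in the order given above. For every contour system with $k$ cells and $|\Om_1|,|\Om_2|\ge kL^3$,
\[
\mathbb P\Big(\xi=\xi^*\text{ on }\cC,\ \text{ and }\ n_\bsi(\Om_\si\cup\cC)\le\tfrac12\eta^{3/4}N|\Om_\si|\ \text{ for }\si=1,2\Big)\le e^{-N^{3/5}k}.
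\]
\end{thm}

The proof occupies the next four sections.

\section{Reduction to a variational problem}\label{s:var}

Let $a=(a_1,a_2)$ be the annihilation fields. For $E\subset\La$ we define the quadratic forms
\begin{gather*}
K(E)=\sum_\si\kappa_\si\int_E\nabla a_\si^*\cdot\nabla a_\si,\\
V(E)=\frac12\sum_{\si,\si'}\int_Edx\int_\La dy\;v^N_{\si\si'}(x-y)\,a_\si^*(x)a_{\si'}^*(y)a_{\si'}(y)a_\si(x),\\
\mathcal E(E)=N^{-1}\big(K(E)+V(E)-\mu\cdot\bn(E)\big)+\tfrac12|E| .
\end{gather*}
They are additive in $E$. For a cube $Q$, let $n_+(Q)$ be the number of particles in $Q$ which are not in the constant orbital of $Q$. Square roots of vectors are taken componentwise, and we put
\[
w^{(\si)}=\sqrt{r^{(\si)}},\qquad u(Q)=\sqrt{\frac{\bn(Q)}{N|Q|}},\qquad D(Q)=\min_\si|u(Q)-w^{(\si)}|^2 .
\]
The next proposition says that a cube of low energy contains a condensate of a single species. It is proved in Appendix \ref{a:local} by the methods of Lieb and Yngvason \cite{LY} and Lieb and Seiringer \cite{LS}. This is the only place where \eqref{imm} is used.

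\begin{prop}\label{local}
For every $\lambda>0$ there is $c_\lambda>0$ such that, for each cube $Q$ of side $\lambda$,
\begin{align}
\mathcal E(Q)&\ge c\,n(Q)/N-C|Q|-o(1),\label{loc1}\\
\mathcal E(Q)&\ge c_\lambda\big(n_+(Q)/N+D(Q)\big)-o(1).\label{loc2}
\end{align}
The terms $o(1)$ may depend on $\lambda$, while $c$ and $C$ do not.
\end{prop}

Taking $\lambda=h$, we can fix $0\le\omega=o(1)$ so that the \emph{excess energy} $X(E)=\mathcal E(E)+\omega|E|$ satisfies
\begin{equation}\label{pos}
X(E)\ge0,\qquad K(E)+V(E)+n(E)\le CN\big(X(E)+|E|\big)
\end{equation}
for all unions $E$ of $h$-cubes.

A \emph{state} $\Ga$ is a density matrix for which $K$, $V$ and $n$ have finite expectation. It need not commute with the particle numbers. We write $X(\Ga;E)=\av{X(E)}_\Ga$. We denote by $S(\Ga;E)$ the von Neumann entropy of the restriction $\Ga_E$ of $\Ga$ to $E$, multiplied by $T/N$. On a unit cube $\Delta$, comparison with the ideal Neumann gas with Hamiltonian $\vartheta(K+n)$ gives
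\[
NS(\Ga;\Delta)\le\vartheta\av{K(\Delta)+n(\Delta)}_\Ga+CT(1+T/\vartheta)^{3/2}.
\]
Since $T\le\vartheta N^{2/5}$, subadditivity and \eqref{pos} give, for unions $E$ of unit cubes,
\begin{equation}\label{ent}
S(\Ga;E)\le o(1)\big(X(\Ga;E)+|E|\big).
\end{equation}
The free energy functional is $G(\Ga;E)=X(\Ga;E)-S(\Ga;E)$, and $G(\Ga)=G(\Ga;\La)$. It is superadditive in $E$, and by \eqref{ent}
\begin{equation}\label{GX}
G(\Ga;E)\ge\tfrac12X(\Ga;E)-o(1)|E| .
\end{equation}
The Gibbs state minimizes $G$, and the minimum is
\begin{equation}\label{G0}
G_0=(\tfrac12+\omega)|\La|-\frac TN\log\Tr e^{-H/T}.
\end{equation}

We shall use Dyson's upper bound \cite{Dy}, in the form of \cite[Theorem 2.2]{LSSY}. In the original units, the ground state energy per particle of species $\si$ alone, on a torus at small density $\rho_\si$, is at most $\frac12g_{\si\si}\rho_\si(1+C\rho_\si^{1/3})$. Hence, for $\mu$ in a fixed neighborhood of $\mu^*$, there is a state containing only species $\si$ with
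\begin{equation}\label{trial}
\frac{\av H}{N|\La|}\le-\frac{\mu_\si^2}{2g_{\si\si}}+CN^{-2/3}.
\end{equation}
This state has $G\le o(1)|\La|$. Therefore $G_0\le o(1)|\La|$, and by \eqref{GX} the Gibbs state has excess energy $o(1)|\La|$.

To pass from probabilities to free energies we use the following inequality, proved in Appendix \ref{a:trace}.

\begin{prop}\label{trace}
Let $F\ge0$ and $U$ be symmetric functions of the particle configuration, Lipschitz for fixed particle numbers. Suppose that $U$ is bounded below and that $U\le F-\sum_i\kappa_{\si_i}|\nabla_iF|^2$ almost everywhere. Then for $0<\tau\le\min(1,1/T)$
\[
\int e^{-\tau F}\,d\mathbb P\le\Big(\frac{\Tr e^{-(H+U)/T}}{\Tr e^{-H/T}}\Big)^{\tau T}.
\]
\end{prop}

Fix a contour system as in Theorem \ref{peierls}. Let $0\le\psi_\si\le1$ be equal to $1$ within distance $3L/4$ of $\Om_\si$ and to $0$ beyond distance $L$, with $|\nabla\psi_\si|\le4/L$. The function
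\[
\Phi=L^3\sum_{z\in\cC}\dist(\varrho_z,I_{\xi^*_z})+\sum_\si\Big(\frac{n_\bsi(\psi_\si)}N-\frac12\eta^{3/4}|\Om_\si|\Big)_+
\]
vanishes on the event in Theorem \ref{peierls}. By (G2),
\begin{equation}\label{bdry}
n(\partial_\si)\le CN(L^3k+\Phi),\qquad n_\bsi(\partial_\si)\le CN(\eta L^3k+\Phi).
\end{equation}

\begin{thm}\label{var}
In the setting of Theorem \ref{peierls}, every state $\Ga$ satisfies
\[
G(\Ga)+\tfrac12\av\Phi_\Ga\ge G_0+c\,\eta^{2/3}L^2k .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{peierls}, given Theorem \ref{var}]
Take $F=N\Phi$. Each point lies in the support of boundedly many $\phi_z$, and $|\nabla\phi_z|^2\le4\phi_z/L^2$. Wherever $\dist(\varrho_z,I_{\xi^*_z})$ has a nonzero gradient we have $|\varrho_z|\le C+\dist(\varrho_z,I_{\xi_z^*})$. For $\xi^*_z=0$ this holds because $\varrho_z$ must then lie in the closure of $I_1\cup I_2$. The gradient of $\psi_\si$ is supported in $\partial_\si$. Together with \eqref{bdry}, these facts give
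\[
\sum_i\kappa_{\si_i}|\nabla_iF|^2\le CNL^{-2}(L^3k+\Phi).
\]
We may therefore apply Proposition \ref{trace} with $U=N(\Phi/2-CLk)$ and $\tau=\min(1,1/T)$. By the Gibbs variational principle and Theorem \ref{var},
\[
\mathbb P(\Phi=0)\le\exp\big(-\tau N(c\eta^{2/3}L^2-CL)k\big).
\]
Finally $\tau N\ge N^{3/5}$, and $c\eta^{2/3}L^2-CL\ge1$ for large $L$.
\end{proof}

Since $G\ge G_0$, it is enough to prove Theorem \ref{var} for states with
\begin{equation}\label{smallPhi}
\av\Phi_\Ga\le L^2k .
\end{equation}

\section{The energy of a contour}\label{s:energy}

We show that a state satisfying \eqref{smallPhi} has excess energy at least of order $\eta^{2/3}L^2k$ in the core. We then dispose of the case in which the excess energy is much larger.

For a union $E$ of unit cubes, let $\sD(E)$ be the sum of $D(Q)$ over the cubes $Q\subset E$ of side $1$ or $2$ with integer corners. By \eqref{loc2} and the definition of $D$,
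\begin{equation}\label{DX}
\av{\sD(E)}_\Ga\le CX(\Ga;E)+o(1)|E|,\qquad n(E)\le CN\big(|E|+\sD(E)\big).
\end{equation}

\begin{lem}\label{iso}
There is $c_*>0$, independent of $\eta$, such that the following holds for large $L$. If $\sD(\La_z^*)\le c_*\eta^{2/3}L^2$, then there is $\si$ such that $|\varrho_{z'}-r^{(\si)}|\le\eta/2$ for $z'=z$ and for all $z'$ adjacent to $z$.
\end{lem}

\begin{proof}
Write $\sD=\sD(\La_z^*)$. Give each unit cube $\Delta\subset\La_z^*$ a color $\si(\Delta)$ which attains the minimum in $D(\Delta)$. Then
\begin{equation}\label{color}
|\bn(\Delta)/N-r^{(\si(\Delta))}|\le C\big(D(\Delta)^{1/2}+D(\Delta)\big).
\end{equation}
Suppose that two unit cubes with a common face have different colors, and let $Q\subset\La_z^*$ be a cube of side $2$ containing them. If both unit cubes have small $D$, then both components of $u(Q)$ are bounded below, so $D(Q)\ge c$. Hence there are at most $C\sD$ such faces.

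By the relative isoperimetric inequality in a cube, all but $C\sD^{3/2}$ unit cubes have the same color $\si$. By \eqref{color} and the Schwarz inequality,
\[
\sum_{\Delta\subset\La_z^*}|\bn(\Delta)/N-r^{(\si)}|\le C\big(\sD^{3/2}+L^{3/2}\sD^{1/2}+\sD\big)\le C\big(c_*^{3/2}\eta L^3+L^{5/2}\big).
\]
The function $\phi_{z'}$ is supported in $\La_z^*$ and varies by at most $2/L$ on a unit cube. Thus $|\varrho_{z'}-r^{(\si)}|\le C(c_*^{3/2}\eta+L^{-1/2})$, which proves the lemma.
\end{proof}

\begin{prop}\label{wall}
If $\Ga$ satisfies \eqref{smallPhi}, then $X(\Ga;\cC^0)\ge c\,\eta^{2/3}L^2k$.
\end{prop}

\begin{proof}
Let $z\in\cC$ be incorrect for $\xi^*$. If $\sD(\La_z^*)\le c_*\eta^{2/3}L^2$, then by Lemma \ref{iso} we have $\dist(\varrho_{z'},I_{\xi^*_{z'}})\ge\eta/2$ for $z'=z$ or for some adjacent $z'$. In any configuration this happens for at most $C\Phi/(\eta L^3)$ cells $z$. The cubes $\La_z^*$ have bounded overlap, so (G3) gives
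\[
\sD(\cC^0)\ge c\,\eta^{2/3}L^2\Big(\frac k{7^3}-\frac{C\Phi}{\eta L^3}\Big).
\]
We take expectations and use \eqref{smallPhi} and \eqref{DX}.
\end{proof}

For $t\ge0$ let $\cC_t$ be the set of points at distance more than $t$ from $\Om_1\cup\Om_2$.

\begin{prop}\label{crude}
If $\Ga$ satisfies \eqref{smallPhi}, then
$G(\Ga)\ge G_0+\frac12X(\Ga;\cC_{2\sqrt L})-CL^{5/2}k$.
\end{prop}

\begin{proof}
We use localization in Fock space, see \cite{HLS}. For a Lipschitz function $0\le f\le1$, let $\Ga^f$ be the state whose normal ordered correlations are those of $\Ga$ with $a(x)$ replaced by $f(x)a(x)$. If $f_1^2+f_2^2=1$, the isometry $\varphi\mapsto(f_1\varphi,f_2\varphi)$ maps $\Ga$ to a state on two copies of Fock space, with marginals $\Ga^{f_1}$ and $\Ga^{f_2}$. So the entropy of $\Ga$ is at most the sum of their entropies. The IMS formula and $v\ge0$ give
\[
\av H_{\Ga^{f_1}}+\av H_{\Ga^{f_2}}\le\av H_\Ga+C\av{n(|\nabla f_1|^2+|\nabla f_2|^2)}_\Ga .
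\]
Choose $f_2=0$ outside $\cC$ and $f_2=1$ on $\cC_{\sqrt L}$, with $|\nabla f_i|\le CL^{-1/2}$. By \eqref{bdry} the last term is at most $CNL^2k$.

The state $\Ga^{f_2}$ has no particles outside $\cC$ and agrees with $\Ga$ on $\cC_{\sqrt L}$. Applying \eqref{GX} and \eqref{pos} to it on $\cC$, we obtain
\begin{equation}\label{cr1}
G(\Ga)\ge G(\Ga^{f_1})+\tfrac12X(\Ga;\cC_{2\sqrt L})-(\tfrac12+o(1))|\cC|-CL^2k .
\end{equation}

The state $\Ga^{f_1}$ has no particles in $\cC_{\sqrt L}$. We fill this hole with the Gibbs state, localized by a function of bounded gradient which equals $1$ on $\cC_{3\sqrt L}$ and $0$ outside $\cC_{2\sqrt L}$. The Gibbs state is translation invariant with excess energy density $o(1)$, and $|\cC\setminus\cC_{4\sqrt L}|\le CL^{5/2}k$. By \eqref{pos} the filling has
\[
\av H/N\le(-\tfrac12+o(1))|\cC|+CL^{5/2}k .
\]
It does not interact with $\Ga^{f_1}$, and its entropy is nonnegative. Using the product of the two as a trial state gives
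\[
G_0\le G(\Ga^{f_1})+(-\tfrac12+o(1))|\cC|+CL^{5/2}k .
\]
Together with \eqref{cr1} this proves the proposition.
\end{proof}

\section{Constrained minimizers}\label{s:glue}

Let $G_\si\ge G_0$ be the minimum of $G$ over the states with
\begin{equation}\label{constr}
\av{n_\bsi(\La)}\le\eta^{3/4}N|\La| .
\end{equation}
It is attained by a translation invariant state $\nu_\si$. Indeed, either the Gibbs state satisfies \eqref{constr}, or we lower $\mu_\bsi$ until the corresponding Gibbs state satisfies it with equality. In both cases the Gibbs variational principle shows that this state is a minimizer. We need only two properties of $\nu_\si$.

\begin{lem}\label{fill}
For every union $E$ of $h$-cubes, $X(\nu_\si;E)\le o(1)|E|$. For every union $E$ of unit cubes, $G(\nu_\si;E)\le G_\si|E|/|\La|$.
\end{lem}

\begin{proof}
By translation invariance $X(\nu_\si;E)$ is proportional to $|E|$. The state in \eqref{trial} satisfies \eqref{constr}, so $G_\si\le o(1)|\La|$. The first claim now follows from \eqref{GX}.

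For the second claim we use the argument of Shearer's inequality \cite{CGFS}. Enumerate the unit cubes $\Delta_1,\Delta_2,\dots$, and put $E_i=\Delta_1\cup\dots\cup\Delta_i$. Strong subadditivity \cite{LR} gives
\[
S(\nu_\si;E)\ge\sum_{i:\,\Delta_i\subset E}\big(S(\nu_\si;E_i)-S(\nu_\si;E_{i-1})\big).
\]
Averaging over the integer translates of $E$, we get $S(\nu_\si;E)\ge S(\nu_\si;\La)|E|/|\La|$.
\end{proof}

Let $\Om$ be a union of blocks and $|\partial\Om|$ the area of its boundary. Let $Z$ be the set of points within distance $3M$ of $\partial\Om$, so that $|Z|\le CM|\partial\Om|$. For a state $\Ga$ put
\begin{equation}\label{err}
\mathcal R_\si=\eta^{3/4}|\partial\Om|+\frac{\av{n_\bsi(Z)}_\Ga}{MN}+C_MX(\Ga;Z),
\end{equation}
with $C_M$ large enough. The next proposition joins $\Ga$ inside $\Om$ to $\nu_\si$ outside.

\begin{prop}\label{glue}
For every state $\Ga$ there is a state $\tilde\Ga$ with the following properties.
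\begin{itemize}
\item[(a)] On the set of points at distance more than $M$ from $\partial\Om$, it is the product of the restrictions of $\Ga$ to the part in $\Om$ and of $\nu_\si$ to the part in $\Om^c$.
\item[(b)] $\av{n_\bsi(\La)}_{\tilde\Ga}\le\av{n_\bsi(\Om\cup Z)}_\Ga+\av{n_\bsi(\Om^c)}_{\nu_\si}$.
\item[(c)] $X(\tilde\Ga;Z)\le C\mathcal R_\si$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\si=1$ and $\nu=\nu_1$. We denote the fields of $\Ga$ and $\nu$ by $a$ and $b$, and write $|a|^2=a_1^*a_1+a_2^*a_2$.

The boundary of $\Om$ consists of $|\partial\Om|/M^2$ faces of blocks. A face $P$ separates a block $Q_P^-\subset\Om$ from a block $Q_P^+\subset\Om^c$. Let $\hat Q_P\subset Z$ be the cube of side $3M$ concentric with $Q_P^+$. The interpolation will take place in the layer
\[
\Sigma=\{x:0<\dist(x,\Om)<h\}.
\]
This is a union of $h$-cubes, and $|\Sigma|\le Ch|\partial\Om|$. Let $\Sigma_P\subset\Sigma$ be the prism of height $h$ whose base is $P$ with a rim of width $\sqrt M$ removed.

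\smallskip
\emph{Step 1: measuring the phases.} For a block $Q$ let $Q^\circ$ be the concentric cube of side $M/2$, and put $A=|Q^\circ|^{-1/2}\int_{Q^\circ}a$. The coherent states of these two modes give a resolution of the identity $\pi^{-2}\int_{\mathbb C^2}|y\rangle\langle y|\,dy$, as in \cite{Gi}. We regard it as a measurement, and apply it to $\Ga$ once in each block of the form $Q_P^+$.

This produces random vectors $\zeta_P=y/\sqrt{N|Q^\circ|}\in\mathbb C^2$, and a conditional state $\Ga^\zeta$ on the complement of the measured cubes. The average of $\Ga^\zeta$ is the restriction of $\Ga$ to that complement, which contains the $M/4$-neighborhood of $\Om$. Independently, we measure $\nu$ in the blocks $Q_P^-$ and obtain $\zeta_P'$ and $\nu^\zeta$. We write $\E$ for the average over all outcomes.

The measurement represents $y_\si$ by $A_\si$, and $|y_\si|^2$ by $A_\si^*A_\si+1$. Moreover, if $\bar\varphi$ is the mean of a function $\varphi$ over $Q^\circ$, then $\int_{\hat Q_P}|\varphi-\bar\varphi|^2\le C\min_s\int_{\hat Q_P}|\varphi-s|^2$. Hence
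\begin{gather}
\E\int_{\Sigma_P}\av{|a(x)-\sqrt N\zeta_P|^2}_{\Ga^\zeta}\,dx\le C\av{n_+(\hat Q_P)+1}_\Ga,\label{m1}\\
\E\,|\zeta_{P,2}|^2\le\frac{C\av{n_2(Q_P^+)+1}_\Ga}{NM^3}.\label{m2}
\end{gather}
The measurement of $|y_\si|$ is diagonal in the occupation number $A_\si^*A_\si$. When this number equals $l$, the variable $|y_\si|^2$ has the Gamma$(l+1)$ law, so $(|y_\si|-\sqrt l)^2$ has mean at most $4$. The occupation numbers commute with $\bn(Q^\circ)$, and the nonnegative differences $n_\si(Q^\circ)-A_\si^*A_\si$ add up to $n_+(Q^\circ)$. Therefore, with $Q=Q_P^+$,
\begin{equation}\label{m3}
\E\min_\si\big|(|\zeta_{P,1}|,|\zeta_{P,2}|)-w^{(\si)}\big|^2\le C\Big\langle D(Q^\circ)+\frac{n_+(Q^\circ)+1}N\Big\rangle_\Ga .
\end{equation}
The same three bounds hold for $\nu$, $b$, $\zeta_P'$ and $Q_P^-$.

Call $P$ \emph{matched} if both $|\zeta_{P,2}|$ and $|\zeta'_{P,2}|$ are at most $|w^{(2)}|/2$. By \eqref{m2}, \eqref{constr} and Markov's inequality,
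\begin{equation}\label{unm}
M^2\,\E\,\#\{\text{unmatched faces}\}\le\frac{C\av{n_2(Z)}_\Ga}{MN}+C\eta^{3/4}|\partial\Om| .
\end{equation}
For a matched face let $\alpha_P\in(-\pi,\pi]$ be the difference of the arguments of $\zeta_{P,1}$ and $\zeta'_{P,1}$. On such a face the vector $(|\zeta_{P,1}|,|\zeta_{P,2}|)$ stays away from $w^{(2)}$. Its squared distance from $w^{(1)}$ is thus bounded by a constant times the minimum in \eqref{m3}, and likewise for $\zeta_P'$. By \eqref{loc2} and Lemma \ref{fill},
\begin{equation}\label{m4}
\E\,\mathbf 1_{\{P\text{ matched}\}}|\zeta_P-e^{i\alpha_P}\zeta_P'|^2\le C_MX(\Ga;\hat Q_P)+o(1).
\end{equation}

\smallskip
\emph{Step 2: aligning the phases.} The functions $\varphi_P=(1-4\dist(\cdot,\Sigma_P)/\sqrt M)_+$ have disjoint supports, and $\int|\nabla\varphi_P|^2\le CM^{3/2}$. Put $\alpha=\sum_{P\text{ matched}}\alpha_P\varphi_P$. Let $\nu^{\zeta}_\pm$ be the images of $\nu^\zeta$ under the gauge transformations $b\mapsto e^{\pm i\alpha}b$. These change only the kinetic energy, and the terms linear in $\nabla\alpha$ cancel in the sum. With $Z'=Z\setminus\Om$ we thus have
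\[
X(\nu^\zeta_+;Z')+X(\nu^\zeta_-;Z')\le2X(\nu^\zeta;Z')+\frac CN\sum_P\int_{Z'}|\nabla\varphi_P|^2\av{|b|^2}_{\nu^\zeta}.
\]
The second term on the left is nonnegative by \eqref{pos}. The density of $\nu$ is a constant, at most $CN$. Hence
\begin{equation}\label{twist}
\E X(\nu^\zeta_+;Z')\le o(1)|Z|+CM^{-1/2}|\partial\Om|\le C\eta|\partial\Om| .
\end{equation}

From now on $b$ is the field of $\nu^\zeta_+$, and $\av\cdot$ refers to $\Ga^\zeta\otimes\nu^\zeta_+$. On $\Sigma_P$ we write $a-b$ as the sum of $a-\sqrt N\zeta_P$, $\sqrt N(\zeta_P-e^{i\alpha_P}\zeta_P')$ and $\sqrt Ne^{i\alpha_P}\zeta_P'-b$. By \eqref{m1}, \eqref{m4} and \eqref{loc2}, the quantity
\[
J=\frac1{Nh^2}\sum_{P\text{ matched}}\int_{\Sigma_P}\av{|a-b|^2}
\]
satisfies
\begin{equation}\label{J}
\E J\le C_MX(\Ga;Z)+o(1)|\partial\Om| .
\end{equation}

\smallskip
\emph{Step 3: the new state.} Let $\Sigma_0$ be $\Sigma$ with the prisms of the matched faces removed. Put
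\[
\chi=\big(1-\dist(\cdot,\Om)/h\big)_+,\qquad\theta=\min\big(1,\dist(\cdot,\Sigma_0)\big),\qquad f_1=\theta\chi,\quad f_2=\theta(1-\chi).
\]
The map $\varphi\mapsto(f_1\varphi,f_2\varphi,(1-f_1^2-f_2^2)^{1/2}\varphi)$ is an isometry. We restrict the product of $\Ga^\zeta$, $\nu_+^\zeta$ and the vacuum to the Fock space over its range. This gives a state $\tilde\Ga^\zeta$ on $\La$ whose normal ordered correlations are those of the field
\[
\tilde a=\theta\big(\chi a+(1-\chi)b\big).
\]
Let $\tilde\Ga=\E\tilde\Ga^\zeta$. At distance more than $M$ from $\partial\Om$ we have $\theta=1$ and $\alpha=0$. The two measurements are independent, so (a) holds. Property (b) follows from $\tilde a_2^*\tilde a_2\le\chi a_2^*a_2+(1-\chi)b_2^*b_2$.

\smallskip
\emph{Step 4: its energy.} Let $U$ be the union of the unit cubes on which $\theta$ is not identically $1$. These lie within bounded distance of a rim or of an unmatched face. The rims have total area at most $4M^{-1/2}|\partial\Om|$, so \eqref{unm} gives $\E|U|\le C\mathcal R_1$.

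Outside $\Sigma\cup U$ the kinetic energy and particle densities of $\tilde\Ga^\zeta$ are those of $\Ga^\zeta$ or of $\nu^\zeta_+$. On $\Sigma\cup U$ we drop the negative term $-\mu\cdot\bn$ and use
\[
\nabla\tilde a=\nabla\theta\,\big(\chi a+(1-\chi)b\big)+\theta\big(\chi\nabla a+(1-\chi)\nabla b\big)+\theta\nabla\chi\,(a-b).
\]
The first two terms are controlled by $K+n$ of the two states. The last is supported in the matched prisms and contributes at most $CJ$ to $X$.

Two interacting points which are both outside $\Sigma$ lie on the same side of it, since $R_0/N<h$. Their pair density is at most that of the state on that side. For pairs with a point in $\Sigma$ we expand $\tilde a(x)\tilde a(y)$ into four terms. The terms $aa$ and $bb$ are controlled by $V(\Sigma)$ of the two states. The mixed terms contribute to $X$ at most $CI$, where
\[
I=\frac1N\sum_{\si,\si'}\int_\Sigma dx\int dy\;v_{\si\si'}^N(x-y)\Big(\av{|a(x)|^2}\av{|b(y)|^2}+\av{|b(x)|^2}\av{|a(y)|^2}\Big).
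\]
The gauge transformation does not change the density, so the two factors in each product are independent random variables. We have $\E\av{|b|^2}\le CN$ and $\int v^N\le C/N$. If $\Sigma^+$ is the $h$-neighborhood of $\Sigma$, then by \eqref{pos}
\begin{equation}\label{I}
\E I\le C\av{n(\Sigma^+)}_\Ga/N\le C\big(X(\Ga;Z)+h|\partial\Om|\big).
\end{equation}

We collect these estimates and apply both parts of \eqref{pos} to the conditional states:
\[
X(\tilde\Ga^\zeta;Z)\le C\Big(X\big(\Ga^\zeta;(Z\cap\Om)\cup\Sigma\big)+X(\nu^\zeta_+;Z')+|\Sigma|+|U|+I+J\Big).
\]
The first term has average at most $X(\Ga;Z)$. Now (c) follows from \eqref{twist}, \eqref{J}, \eqref{I} and the bounds on $|\Sigma|$ and $\E|U|$.
\end{proof}

\emph{Remark.} Inside $\Sigma$ the short range correlations between the two gases are missing, and the energy density is wrong by a factor of order one. This is why the layer has to be thin. A thin layer is affordable only because $a$ and $b$ have been made almost equal there.

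\section{The lower bound}\label{s:lower}

We can now compare the free energy of an arbitrary region with the bulk value. There is no error proportional to the volume.

\begin{thm}\label{region}
Let $\Om$, $Z$ and $\mathcal R_\si$ be as in \eqref{err}. If $\av{n_\bsi(\Om\cup Z)}_\Ga\le\eta^{3/4}N|\Om|$, then
\[
G(\Ga;\Om)\ge\frac{|\Om|}{|\La|}G_0-C\mathcal R_\si .
\]
\end{thm}

\begin{proof}
Let $\tilde\Ga$ be the state of Proposition \ref{glue}. By (b) and the translation invariance of $\nu_\si$, it satisfies \eqref{constr}. Hence $G(\tilde\Ga)\ge G_\si$. By (a), (c) and \eqref{pos},
\[
X(\tilde\Ga;\La)\le X(\Ga;\Om)+X(\nu_\si;\Om^c)+C\mathcal R_\si .
\]
The Araki--Lieb inequality \cite{AL}, property (a) and subadditivity give
\begin{align*}
S(\tilde\Ga;\La)&\ge S(\Ga;\Om\setminus Z)+S(\nu_\si;\Om^c\setminus Z)-S(\tilde\Ga;Z)\\
&\ge S(\Ga;\Om)+S(\nu_\si;\Om^c)-S(\Ga;\Om\cap Z)-S(\nu_\si;Z\setminus\Om)-S(\tilde\Ga;Z).
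\end{align*}
By \eqref{ent} each of the last three entropies is at most $C\mathcal R_\si$. Using Lemma \ref{fill} we conclude that
\[
G_\si\le G(\Ga;\Om)+G(\nu_\si;\Om^c)+C\mathcal R_\si\le G(\Ga;\Om)+\frac{|\Om^c|}{|\La|}G_\si+C\mathcal R_\si .
\]
The theorem follows because $G_\si\ge G_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{var}]
We may assume \eqref{smallPhi}. By Proposition \ref{crude} we may also assume
\begin{equation}\label{apriori}
X(\Ga;\cC_{2\sqrt L})\le CL^{5/2}k .
\end{equation}

For $t\in8M\mathbb Z\cap[L/4,L/2]$ let $\Om_\si^t$ be the $t$-neighborhood of $\Om_\si$. It is a union of blocks, and $|\partial\Om_\si^t|\le CL^2k$. The corresponding sets $Z=Z_\si^t$ are pairwise disjoint, and by (G1) and (G2) they lie in $\partial_\si\cap\cC_{2\sqrt L}$. There are at least $cL/M$ values of $t$. By \eqref{apriori}, \eqref{bdry} and \eqref{smallPhi}, we can choose one for which
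\[
X(\Ga;Z_\si^t)\le CML^{3/2}k,\qquad\av{n_\bsi(Z_\si^t)}_\Ga\le C\eta MNL^2k,\qquad\si=1,2 .
\]
For this $t$, and for $L$ large compared with $C_M$, we have $\mathcal R_\si\le C\eta^{3/4}L^2k$.

The hypothesis of Theorem \ref{region} holds for $\Om_\si^t$. Indeed $\psi_\si=1$ on $\Om_\si^t\cup Z_\si^t$ and $|\Om_\si|\ge kL^3$, so \eqref{smallPhi} gives
\[
N^{-1}\av{n_\bsi(\Om_\si^t\cup Z_\si^t)}_\Ga\le\tfrac12\eta^{3/4}|\Om_\si|+L^2k\le\eta^{3/4}|\Om_\si^t| .
\]
The sets $\Om_1^t$ and $\Om_2^t$ are disjoint, and the rest $E$ of the torus satisfies $\cC^0\subset E\subset\cC$. Superadditivity, Theorem \ref{region} and \eqref{GX} yield
\[
G(\Ga)\ge\Big(1-\frac{|E|}{|\La|}\Big)G_0-C\eta^{3/4}L^2k+\tfrac12X(\Ga;\cC^0)-o(1)|E| .
\]
Recall that $G_0\le o(1)|\La|$ and $|E|\le L^3k$. By Proposition \ref{wall},
\[
G(\Ga)\ge G_0+\big(c\eta^{2/3}-C\eta^{3/4}-o(1)\big)L^2k .
\]
The constants $c$ and $C$ do not depend on $\eta$, so the theorem follows for small $\eta$.
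\end{proof}

This also completes the proof of the Peierls bounds.

\section{Proof of Theorem \ref{main}}\label{s:proof}

We first show that the torus is typically filled with a single phase. The threshold between small and large contours will be chosen according to the configuration.

\begin{prop}\label{pure}
For $\eta,M,L,\vartheta$ chosen as above and all large $m$,
\[
\mathbb P\Big(\min_\si\Big|\frac{\bn(\La)}{N|\La|}-r^{(\si)}\Big|\le C\eta^{1/8}\Big)\ge\frac12 .
\]
\end{prop}

\begin{proof}
Let $\mathcal G$ be the event $\sD(\La)\le m^3=|\La|/L^3$. The Gibbs state has excess energy $o(1)|\La|$, so $\mathbb P(\mathcal G)\ge3/4$ by \eqref{DX}. On $\mathcal G$, Lemma \ref{iso} shows that the contours contain at most $Cm^3\eta^{-2/3}L^{-2}\le\eta m^3$ cells.

Let $\bar\jmath$ be the largest integer with $2^{\bar\jmath}\le m/4$. Let $q_i$ be the number of contours with diameter in $[2^i,2^{i+1})$. Let $j$ be the first index $0\le i<\bar\jmath$ with
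\[
8^{i+1}q_i>2^{-i-1}\eta m^3,
\]
and put $j=\bar\jmath$ if there is none. We erase the small contours with this $j$. Their hulls contain at most $\sum_{i<j}8^{i+1}q_i\le\eta m^3$ cells.

Outside the hulls, the cells of $\Om_\si$ had label $\si$ before the erasure. Each of them contains at most $C\eta NL^3$ particles of species $\bsi$. On the hulls and on $\cC$ we use \eqref{DX}. Thus, on $\mathcal G$,
\begin{equation}\label{minor}
n_\bsi(\Om_\si\cup\cC)\le C\eta N|\La|,\qquad\si=1,2 .
\end{equation}

Suppose that $\mathcal G$ occurs and $|\Om_2|<\eta^{1/8}|\La|$. Then $n_2(\La)\le C\eta^{1/8}N|\La|$ by \eqref{minor} and \eqref{DX}. Since $\mu^*\cdot r^{(\si)}=1$ for both $\si$, summing \eqref{color} over the unit cubes gives $|\mu^*\cdot\bn(\La)/(N|\La|)-1|\le CL^{-3/2}$. Hence $\bn(\La)/(N|\La|)$ is within $C\eta^{1/8}$ of $r^{(1)}$. The same holds with the species exchanged.

It remains to bound the probability that $\mathcal G$ occurs and $|\Om_1|,|\Om_2|\ge\eta^{1/8}|\La|$. In this case $\cC\ne\emptyset$ by (G1), and $|\Om_\si|\ge\eta|\La|\ge kL^3$. By \eqref{minor}, the event in Theorem \ref{peierls} occurs for the contour system of the configuration. Each component of $\cC$ has at least $2^j$ cells, and
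\[
k\ge k_j:=\max\big(2^j,\ \eta\,8^{-j}m^3/16\big).
\]
For $j<\bar\jmath$ the second bound follows from $k\ge2^jq_j$. For $j=\bar\jmath$ and large $m$ the maximum equals $2^j$.

There are at most $m^3C^l$ connected sets of $l$ labelled cells. Write $A=N^{3/5}$. By Theorem \ref{peierls}, the contour systems belonging to a given $j$ have total probability at most
\[
e^{-Ak_j/2}\exp\Big(m^3\sum_{l\ge2^j}C^le^{-Al/2}\Big)\le\exp\big(-Ak_j/2+m^3e^{-2^jA/4}\big)\le e^{-k_j}.
\]
Here we used that $e^{-2^jA/4}\le\eta8^{-j}/16$ for all $j$ once $N$ is large. Since $k_j\ge(\eta m^3)^{1/4}/2$, the sum over $j\le\bar\jmath$ tends to $0$ as $m\to\infty$.
\end{proof}

We now prove Theorem \ref{main}. The rescaled pressure
\[
p(\mu)=\lim_{m\to\infty}\frac T{N|\La|}\log\Tr e^{-H/T}
\]
is $N^4$ times the original one, and its subgradients are $N^2$ times the original densities. The hypotheses of the theorem imply that $N^{-1}+TN^{-2/5}$ tends to $0$ with $\eps_0$. The rescaled density is $r=N^2\rho=tr^{(1)}+(1-t)r^{(2)}$, with $t,1-t\ge c\delta$.

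We first locate the chemical potential. By \eqref{GX} and \eqref{G0}, $p(\mu^*)-\mu^*\cdot r\le-\frac12+o(1)$. Averaging the two bounds \eqref{trial} with weights $t$ and $1-t$ gives, in a fixed neighborhood of $\mu^*$,
\[
p(\mu)-\mu\cdot r\ge-\frac12+\frac{t(\mu_1-\mu_1^*)^2}{2g_{11}}+\frac{(1-t)(\mu_2-\mu_2^*)^2}{2g_{22}}-CN^{-2/3}.
\]
So the convex function $p(\mu)-\mu\cdot r$ has a minimizer $\hat\mu$, and $|\hat\mu-\mu^*|$ is as small as we wish when $\eps_0$ is small. In particular $r\in\partial p(\hat\mu)$, and Proposition \ref{pure} applies to all $\mu$ in a neighborhood of $\hat\mu$.

If $p$ is differentiable at such a $\mu$, then $\bn(\La)/(N|\La|)$ converges in probability to $\nabla p(\mu)$, by the exponential Chebyshev inequality. By Proposition \ref{pure}, $\nabla p(\mu)$ lies in one of the closed discs $B_\si$ of radius $C\eta^{1/8}$ around $r^{(\si)}$.

The subdifferential of a finite convex function at a point is the convex hull of the limits of its gradients at nearby points \cite[Theorem 25.6]{Ro}. Hence $\partial p(\hat\mu)$ is the convex hull of the two convex sets $\partial p(\hat\mu)\cap B_1$ and $\partial p(\hat\mu)\cap B_2$.

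We choose $\eta$ so small that the discs are disjoint and have radius less than $\delta|r|$. Neither disc contains $r$, because $r_1,r_2\ge\delta|r|$. So both sets are nonempty, and $r$ lies on a segment joining a point of one to a point of the other. Returning to the original units proves Theorem \ref{main}. \qed

\appendix

\section{Proof of Proposition \ref{local}}\label{a:local}

It is enough to treat $\mu=\mu^*$. Indeed the change of $\mu$ costs at most $\vartheta n(Q)/N$, and $n(Q)/N\le C|Q|(D(Q)+1)$. We keep only the interactions within $Q$ and fix the particle numbers in $Q$. Put $e(r)=\frac12\sum g_{\si\si'}r_\si r_{\si'}$. For $r\in[0,\infty)^2$, condition \eqref{imm} gives
\begin{equation}\label{W}
e(r)-\mu^*\cdot r+\tfrac12=\tfrac12(\mu^*\cdot r-1)^2+(g_{12}-\sqrt{g_{11}g_{22}})\,r_1r_2\ge c\min_\si|\sqrt r-w^{(\si)}|^2 .
\end{equation}
To see this, note that as a function of $\sqrt r$ the middle expression has two nondegenerate zeros and grows quartically. Fix $A\ge1$ such that $e(r)-1\ge(|\mu^*|+1)(r_1+r_2)$ whenever $r_1+r_2\ge A$.

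Let $0<\eps_1<1$ be arbitrary. We choose successively $\eps$ small, $B_0$ large, $\theta$ small and $N$ large. Divide $Q$ into $J$ small cubes $q$ of side $b$, with $B:=Nb^3\in[B_0,2B_0]$, and put $R=\theta b$. Let $t_i$ be the distance from particle $i$ to the nearest other particle $j(i)$ in its small cube. Distances in this appendix are Euclidean. Split $K=K^{\rm in}+K^{\rm out}$, where $K^{\rm in}$ collects the integrals of $\kappa_{\si_i}|\nabla_i\Psi|^2$ over $\{t_i\le R\}$. Then
\begin{equation}\label{split}
K+V\ge\tfrac12(\eps K+K^{\rm out})+\sum_qH_q,\qquad H_q=\tfrac\eps2K_q+(1-\eps)(K_q^{\rm in}+V_q),
\end{equation}
where the forms with index $q$ involve only the particles in $q$, with Neumann conditions.

\medskip\noindent
{\bf A small cube.} Dyson's lemma \cite[Lemma 2.5]{LSSY} states the following. If $\mathcal B$ is a convex set containing $0$, and $U$ is a radial probability density vanishing for $|x|<R_0/N$, then
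\[
\int_{\mathcal B}(\kappa_\si+\kappa_{\si'})|\nabla\varphi|^2+v^N_{\si\si'}|\varphi|^2\ge\frac{g_{\si\si'}}N\int_{\mathcal B}U|\varphi|^2 .
\]
We take $U$ uniform on $R_0/N<|x|<R$. We assign to particle $i$ the fraction $\gamma_{ij}=\kappa_{\si_i}/(\kappa_{\si_i}+\kappa_{\si_j})$ of its interaction with $j$, so that $\gamma_{ij}+\gamma_{ji}=1$. We apply the lemma in the variable $x_i$, on the Voronoi cell of each other particle in $q$ intersected with the ball of radius $R$ around it. This gives
\[
K_q^{\rm in}+V_q\ge W_q:=\frac1N\sum_i\gamma_{i\,j(i)}\,g_{\si_i\si_{j(i)}}U(t_i).
\]

Let $q$ contain $Br_\si$ particles of species $\si$, and suppose first that $r_1+r_2\le3A$. Then $W_q$ is bounded uniformly in $N$, while the Neumann gap of $\frac\eps2K_q$ is of order $\eps b^{-2}$ and diverges. So the lowest eigenvalue of $\frac\eps2K_q+(1-\eps)W_q$ differs by $o(1)$ from the mean of $(1-\eps)W_q$ over uniformly distributed positions. The mean of $W_q$ is at least
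\[
(1-2\theta)^3(1-15AB\theta^3)\,\frac1B\sum_{i<j}g_{\si_i\si_j}.
\]
With our choice of parameters it follows that $H_q/B\ge e(r)-\eps_1$. No permutation symmetry was used.

If $r_1+r_2>3A$, we divide the particles into groups of between $AB$ and $3AB$. Treating the groups separately only decreases $V_q$ and the sets $\{t_i\le R\}$. By the choice of $A$, we get $H_q/B\ge(|\mu^*|+1)(r_1+r_2)$.

In both cases $H_q/B-\mu^*\cdot r+\frac12\ge cD(q)-\eps_1$, where in the first case we use \eqref{W}. Inserting this in \eqref{split},
\begin{equation}\label{sum}
\mathcal E(Q)\ge\frac{\eps K+K^{\rm out}}{2N}+c\,b^3\sum_qD(q)-\eps_1|Q| .
\end{equation}
Since $b^3\sum_qD(q)\ge n(Q)/2N-C_0|Q|$ for a constant $C_0$, this proves \eqref{loc1}.

\medskip\noindent
{\bf Condensation.} If $n(Q)\ge4C_0N|Q|$, then $b^3\sum_qD(q)\ge n_+(Q)/4N$. Otherwise, fix all particles but the $i$-th. The set $O=\{x_i\in Q:t_i\le R\}$ has volume at most $5R^3n(Q)\le CB\theta^3|Q|$, which is less than $\eps^{3/2}|Q|$ for small $\theta$. As in \cite{LS}, the Poincar\'e--Sobolev and H\"older inequalities give, for $\varphi$ with mean $\bar\varphi$ on $Q$,
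\[
\|\varphi-\bar\varphi\|_2^2\le C\|\nabla\varphi\|_{6/5}^2\le C\lambda^2\Big(\int_{Q\setminus O}|\nabla\varphi|^2+\eps\int_Q|\nabla\varphi|^2\Big).
\]
Hence $n_+(Q)\le C\lambda^2(K^{\rm out}+\eps K)$. In either case \eqref{sum} gives
\begin{equation}\label{sum2}
\mathcal E(Q)\ge c_\lambda\Big(\frac{n_+(Q)}N+b^3\sum_qD(q)\Big)-\eps_1|Q|,
\end{equation}
with $c_\lambda$ independent of $\eps_1$.

\medskip\noindent
{\bf From the small cubes to $Q$.} Fix a species $\si$. Let $a_q$ annihilate its constant orbital on $q$, and put $y_q=(n_\si(q)+1)^{1/2}$. For $q\ne q'$, the operator $a_q^*a_{q'}$ maps the sector with $(l,l')$ particles in $(q,q')$ to the sector $(l+1,l'-1)$, with norm at most $\sqrt{(l+1)l'}$. This is bounded by $y_qy_{q'}$ in both sectors. Therefore $\operatorname{Re}a_q^*a_{q'}\le y_qy_{q'}$, and this also holds for $q=q'$.

The occupation of the constant orbital of $Q$ is $J^{-1}\sum_{q,q'}a_q^*a_{q'}\le J\bar y^2$, where $\bar y$ is the mean of the $y_q$. Thus
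\[
\sum_q(y_q-\bar y)^2\le n_+(Q)+J .
\]
Let $\bar u\in\mathbb R^2$ have the components $\bar y/\sqrt B$ of the two species. Since $|y_q/\sqrt B-u_\si(q)|\le B^{-1/2}$, we obtain
\[
b^3\sum_q|u(q)-\bar u|^2\le C\big(n_+(Q)/N+|Q|/B\big).
\]
Each $u_\si(Q)$ is the quadratic mean of the $u_\si(q)$, so $|u(Q)-\bar u|^2\le J^{-1}\sum_q|u(q)-\bar u|^2$. By the triangle inequality,
\[
|Q|D(Q)\le C\Big(b^3\sum_qD(q)+\frac{n_+(Q)}N+\frac{|Q|}B\Big).
\]
Since $\eps_1$ and $1/B$ are arbitrarily small, this and \eqref{sum2} prove \eqref{loc2}. \qed

\section{Proof of Proposition \ref{trace}}\label{a:trace}

We combine Davies' exponential weights \cite{Da} with a standard majorization argument \cite{Bh}. Fix the particle numbers, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H+U$ in this sector. Put $B_t=e^{-tF}e^{-tH}$ and $\Psi_t=B_t\Psi$. We have
\[
\operatorname{Re}\nabla_i(e^{-tF}\bar\Psi_t)\cdot\nabla_i(e^{tF}\Psi_t)=|\nabla_i\Psi_t|^2-t^2|\nabla_iF|^2|\Psi_t|^2 .
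\]
Hence, for $0<t\le1$,
\[
\frac12\frac d{dt}\|\Psi_t\|^2=-\Big\langle\Psi_t,\Big(H+F-t^2\sum_i\kappa_{\si_i}|\nabla_iF|^2\Big)\Psi_t\Big\rangle\le-\av{\Psi_t,(H+U)\Psi_t}.
\]
The same computation applies on the $l$-th exterior power of the sector, with $H$, $F$ and $U$ replaced by their sums over the $l$ factors. There $H+U$ is bounded below by $\lambda_1+\dots+\lambda_l$. So the singular values $s_1\ge s_2\ge\dots$ of $B_\tau$ satisfy
\[
s_1\cdots s_l\le e^{-\tau(\lambda_1+\dots+\lambda_l)}\qquad\text{for all }l .
\]
By weak majorization of the logarithms, $\sum_ls_l^\gamma\le\sum_le^{-\gamma\tau\lambda_l}$ for every $\gamma>0$. We take $\gamma=1/(\tau T)\ge1$ and sum over the sectors. In terms of Schatten norms this says
\[
\|B_\tau\|_\gamma\le\big(\Tr e^{-(H+U)/T}\big)^{\tau T}.
\]
By H\"older's inequality,
\[
\Tr\big(e^{-\tau F}e^{-H/T}\big)=\Tr\big(B_\tau\,e^{-(1/T-\tau)H}\big)\le\|B_\tau\|_\gamma\,\big(\Tr e^{-H/T}\big)^{1-\tau T}.
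\]
Dividing by $\Tr e^{-H/T}$ completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{AR} A. Aftalion, J. Royo-Letelier: A minimal interface problem arising from a two component Bose Einstein condensate via $\Gamma$-convergence. arXiv:1304.6650.

\bibitem{AN} N. Angelescu, G. Nenciu: On the independence of the thermodynamic limit on the boundary conditions in quantum statistical mechanics. Commun. Math. Phys. {\bf 29}, 15 (1973).

\bibitem{AC} P. Ao, S. T. Chui: Binary Bose--Einstein condensate mixtures in weakly and strongly segregated phases. Phys. Rev. A {\bf 58}, 4836 (1998).

\bibitem{AL} H. Araki, E. H. Lieb: Entropy inequalities. Commun. Math. Phys. {\bf 18}, 160 (1970).

\bibitem{Bh} R. Bhatia: \emph{Matrix Analysis}. Springer (1997).

\bibitem{BKL} J. Bricmont, K. Kuroda, J. L. Lebowitz: First order phase transitions in lattice and continuous systems: extension of Pirogov--Sinai theory. Commun. Math. Phys. {\bf 101}, 501 (1985).

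\bibitem{CP} M. Cassandro, P. Picco: Existence of a phase transition in a continuous quantum system. J. Stat. Phys. {\bf 103}, 841 (2001).

\bibitem{Ch} G. V. Chester: Phys. Rev. {\bf 100}, 446 (1955).

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl, J. B. Shearer: Some intersection theorems for ordered sets and graphs. J. Combin. Theory A {\bf 43}, 23 (1986).

\bibitem{Da} E. B. Davies: Explicit constants for Gaussian upper bounds on heat kernels. Amer. J. Math. {\bf 109}, 319 (1987).

\bibitem{Dy} F. J. Dyson: Ground-state energy of a hard-sphere gas. Phys. Rev. {\bf 106}, 20 (1957).

\bibitem{FV} S. Friedli, Y. Velenik: \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press (2017).

\bibitem{Gi} J. Ginibre: On the asymptotic exactness of the Bogoliubov approximation for many boson systems. Commun. Math. Phys. {\bf 8}, 26 (1968).

\bibitem{GM} M. Goldman, B. Merlet: Phase segregation for binary mixtures of Bose--Einstein condensates. SIAM J. Math. Anal. {\bf 49}, 1947 (2017).

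\bibitem{HLS} C. Hainzl, M. Lewin, J. P. Solovej: The thermodynamic limit of quantum Coulomb systems. Part II. Applications. Adv. Math. {\bf 221}, 488 (2009).

\bibitem{HJLP} Q. He, I. Jauslin, J. Lebowitz, R. Peled: Liquid-vapor transition in a model of a continuum particle system with finite-range modified Kac pair potential. arXiv:2510.24825.

\bibitem{HS} T.-L. Ho, V. B. Shenoy: Binary mixtures of Bose condensates of alkali atoms. Phys. Rev. Lett. {\bf 77}, 3276 (1996).

\bibitem{Io} D. Ioffe: A note on the quantum version of the Widom--Rowlinson model. J. Stat. Phys. {\bf 106}, 375 (2002).

\bibitem{LMP} J. L. Lebowitz, A. Mazel, E. Presutti: Liquid-vapor phase transitions for systems with finite-range interactions. J. Stat. Phys. {\bf 94}, 955 (1999).

\bibitem{LR} E. H. Lieb, M. B. Ruskai: Proof of the strong subadditivity of quantum-mechanical entropy. J. Math. Phys. {\bf 14}, 1938 (1973).

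\bibitem{LS} E. H. Lieb, R. Seiringer: Proof of Bose--Einstein condensation for dilute trapped gases. Phys. Rev. Lett. {\bf 88}, 170409 (2002).

\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej, J. Yngvason: \emph{The Mathematics of the Bose Gas and its Condensation}. Birkh\"auser (2005).

\bibitem{LY} E. H. Lieb, J. Yngvason: Ground state energy of the low density Bose gas. Phys. Rev. Lett. {\bf 80}, 2504 (1998).

\bibitem{MNO} A. Michelangeli, P. T. Nam, A. Olgiati: Ground state energy of mixture of Bose gases. Rev. Math. Phys. {\bf 31}, 1950005 (2019).

\bibitem{Ol} M. Olivieri: A Lee--Huang--Yang type expansion for the thermodynamic energy density of a dilute mixture of Bose gases. arXiv:2505.15976.

\bibitem{OAI} OpenAI: Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprint, github.com/openai/math (2026).

\bibitem{OGS} M. Ota, S. Giorgini, S. Stringari: Magnetic phase transition in a mixture of two interacting Bose gases at finite temperature. arXiv:1812.07411.

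\bibitem{PPW} S. B. Papp, J. M. Pino, C. E. Wieman: Tunable miscibility in a dual-species Bose--Einstein condensate. Phys. Rev. Lett. {\bf 101}, 040402 (2008).

\bibitem{PS} S. A. Pirogov, Ya. G. Sinai: Phase diagrams of classical lattice systems. Theor. Math. Phys. {\bf 25}, 1185 (1975).

\bibitem{Pr} E. Presutti: \emph{Scaling Limits in Statistical Mechanics and Microstructures in Continuum Mechanics}. Springer (2009).

\bibitem{Ro} R. T. Rockafellar: \emph{Convex Analysis}. Princeton University Press (1970).

\bibitem{Ru} D. Ruelle: \emph{Statistical Mechanics: Rigorous Results}. Benjamin (1969).

\bibitem{Sp} G. Spada, L. Parisi, G. Pascual, N. G. Parker, T. P. Billam, S. Pilati, J. Boronat, S. Giorgini: Phase separation in binary Bose mixtures at finite temperature. arXiv:2211.09574.

\bibitem{Ti} E. Timmermans: Phase separation of Bose--Einstein condensates. Phys. Rev. Lett. {\bf 81}, 5718 (1998).

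\end{thebibliography}

\end{document}
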